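\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\br}{\mathbf r}
\newcommand{\bp}{\mathbf p}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{Stability of the Schubart orbit and of H\'enon's interplay orbits in the three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, without a computer, that the Schubart orbit of three equal masses is linearly stable in the plane. We also prove that it continues to a family of collision-free relative periodic orbits which are linearly stable in the plane and in space. These are the stable interplay motions found numerically by H\'enon in 1976. Both results hold for the masses $(1,\mu,\mu)$ with $0<\mu\le 3/2$. On the line, the Schubart orbit is linearly stable for every $\mu>0$ and Lyapunov stable for almost every $\mu>0$. For almost every $\mu\le3/2$, planar motions in which one body shuttles forever between the other two have positive measure. The proofs rest on explicit barriers for the linearized equations.
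\end{abstract}

{\bf AMS classification number:} 70F07, 70F15, 70F16, 70H08, 70H14

\section{Introduction}

In 1956 Schubart \cite{Sch} computed a periodic motion of three equal masses on a line, in which the middle body collides alternately with the outer two. H\'enon \cite{H76} continued it numerically to nonzero angular momentum. The resulting planar family contains the Broucke--H\'enon orbit (see also \cite{Br}) and ends in hierarchical retrograde motions. H\'enon's unexpected finding was that the orbits near Schubart's end of the family are stable. In these \emph{interplay} motions no pair forms a lasting binary, so their stability suggests triple stars of a non-hierarchical kind. He then computed the stability of the Schubart orbit for general masses and found both stable and unstable domains \cite{H77}. The island of bounded collinear motions around the orbit was explored numerically in \cite{HM}.

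The rigorous work on these orbits concerns existence and minimizing properties. Existence of the Schubart orbit was proved by Moeckel \cite{Moe} and Venturelli \cite{Ven}. Kuang, Ouyang, Xie and Yan \cite{KOXY} compared it with planar paths in Jacobi coordinates. They showed that a certain action minimizer is a piece of the Schubart orbit or of the Broucke--H\'enon orbit; see \cite{KY,Yu} for related results. To our knowledge, neither H\'enon's continuation nor the stability of these orbits has been proved. For three equal masses the Euler and Lagrange solutions are unstable, and perturbation theory applies to hierarchical motions. The figure eight \cite{CM} is stable, but the proofs use a computer \cite{KS1,KS2,Rob}.

In this paper we prove that stable interplay motions exist. Consider
\begin{equation}\label{newton}
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad m_1=1,\quad m_2=m_3=\mu,
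\end{equation}
with the center of mass at the origin and binary collisions regularized. The \emph{Schubart orbit} is the collinear solution with $q_2\le q_1\le q_3$ which has no collision on an interval $(0,\tau]$ and satisfies
\begin{equation}\label{bc}
q_2(0)=q_1(0)<q_3(0),\quad \dot q_3(0)=0,\qquad\quad q_1(\tau)=0,\quad \dot q_2(\tau)=\dot q_3(\tau).
\end{equation}
It exists for every $\mu>0$ by \cite{Moe,Ven}, and it extends by symmetry to an orbit of period $4\tau$. It is unique up to scaling (Lemma \ref{unique}).

A \emph{relative periodic orbit} is one that closes up after a rotation. To define its stability, fix the energy and the angular momentum, and factor out the rotations which preserve the latter. The orbit is \emph{linearly stable} if the derivative of its Poincar\'e map is diagonalizable with all eigenvalues on the unit circle.

\begin{theorem}\label{T1}
The Schubart orbit is linearly stable in the collinear problem for every $\mu>0$. It is linearly stable in the planar problem for $0<\mu\le3/2$, in particular for equal masses.
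\end{theorem}

\begin{theorem}\label{T2}
Let $0<\mu\le 3/2$ and fix a negative energy. The Schubart orbit $\gamma_0$ belongs to an analytic family $\gamma_J$ of planar relative periodic orbits, parametrized by the angular momentum $J$ near $0$. For small $J\ne0$:
\begin{enumerate}
\item[(a)] $\gamma_J$ has no collision, and body $1$ swings around bodies $2$ and $3$ in turn, each time in the sense of rotation given by the sign of $J$;
\item[(b)] $\gamma_J$ is linearly stable in the planar problem and in the spatial problem.
\end{enumerate}
\end{theorem}

Our estimates also control the multipliers as functions of $\mu$. This gives nonlinear results without computing any Birkhoff invariant.

\begin{theorem}\label{T3}
\begin{enumerate}
\item[(a)] For almost every $\mu>0$, the Schubart orbit is orbitally Lyapunov stable in the collinear problem.
\item[(b)] For almost every $\mu\in(0,3/2]$ and almost every sufficiently small $J$, each neighborhood of $\gamma_J$ in its reduced planar energy level contains a set of positive measure of orbits which never leave that neighborhood.
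\end{enumerate}
\end{theorem}

By (a), for almost every $\mu$ the regularized collinear problem has a nonempty open set of bounded motions. So the collinear analogue of Herman's question \cite{Her}, whether the nonwandering set is nowhere dense in each energy level, has a negative answer. By (b), scaling and Fubini's theorem, for almost every $\mu\le3/2$ the bounded collision-free interplay motions have positive Lebesgue measure in the planar phase space.

\begin{remark}
The bound $3/2$ comes from a single estimate, \eqref{last}, and we do not claim that it is sharp. Theorem \ref{T3} does not decide any individual value of $\mu$, so for equal masses we prove linear stability only. We construct H\'enon's family near the Schubart orbit and do not follow it as far as the Broucke--H\'enon orbit. Unequal outer masses are treated in Remark \ref{unequal}.
\end{remark}

As in \cite{Rob}, reversing symmetries reduce the monodromy to a fundamental piece of the orbit, here a quarter period. What remains is to find the signs of the entries of two $2\times2$ matrices. We obtain them by comparing the linearized equations with functions built from the orbit itself, so that only crude information about the orbit is needed.

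Section \ref{S2} collects this information, and Section \ref{S3} constructs the return map. Sections \ref{S4} and \ref{S5} determine the signs for variations along and across the line. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S6}, and Theorem \ref{T3} in Section \ref{S7}.

\section{Estimates along the Schubart orbit}\label{S2}

Throughout,
\[
M=1+2\mu,\qquad \nu=\frac{\mu}{1+\mu},\qquad F=1+\frac\mu4 .
\]
Put $\br=q_1-q_2$, $\bl=q_3-q_1$, $\mathbf u=\br+\bl$ and $\bZ=\bl+\nu\br$, with lengths $r,\ell,u,Z$. Then $(\br,\bZ)$ are Jacobi coordinates. After division by $\mu$, the Hamiltonian is
\begin{equation}\label{ham}
H=\frac{1+\mu}2|\bp|^2+\frac{1+\nu}2|\mathbf P|^2-U,\qquad U=\frac1r+\frac1\ell+\frac\mu u .
\end{equation}
The energy $E$ and the angular momentum $J$ will refer to \eqref{ham}. This system is analytic in $\mu$ at $\mu=0$, where it consists of two Kepler problems. At $\mu=0$ the Schubart orbit is a pair of rectilinear Kepler motions with equal periods and opposite phases.

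On the line, let $v=-\dot q_3$ and $w=-\dot q_2$. Then $u=r+\ell$ and
\begin{equation}\label{line}
\begin{aligned}
\dot r&=(1+\mu)w+\mu v, &\qquad \dot w&=-r^{-2}-\mu u^{-2},\\
\dot\ell&=-(1+\mu)v-\mu w, &\qquad \dot v&=\ell^{-2}+\mu u^{-2}.
\end{aligned}
\end{equation}
The pairs $(r,w)$ and $(\ell,-v)$ are canonical, and the kinetic energy is $K=\frac14[M(v+w)^2+(w-v)^2]$. We shall use
\begin{equation}\label{rel}
\begin{gathered}
\dot u=w-v,\qquad (1+\mu)\dot u=\dot r-Mv,\qquad \dot Z=-(1+\nu)v,\\
\ddot r=-(1+\mu)r^{-2}+\mu(\ell^{-2}-u^{-2}),\qquad \ddot u=-r^{-2}-\ell^{-2}-2\mu u^{-2}.
\end{gathered}
\end{equation}
Conditions \eqref{bc} say that $r=v=0$ at $t=0$, and that $r=\ell$, $v=w$ at $t=\tau$. We scale the orbit so that $r(\tau)=\ell(\tau)=1$, and write $V=v(\tau)$ and $Z_0=Z(0)$. At $t=\tau$,
\begin{equation}\label{end}
\dot r=-\dot\ell=MV,\qquad \dot v=-\dot w=-\ddot r=F,\qquad Z=1+\nu,\qquad E=MV^2-2F .
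\end{equation}

\begin{lemma}\label{apriori}
Let $\mu\ge0$. On $(0,\tau)$ the functions $r$ and $u$ increase, $\ell$ decreases, $r$ is concave, and
\[
0<v<V<w,\qquad 0<r<1<\ell<u<2 .
\]
Moreover $-2F<E<0$, and
\begin{gather}
\frac V\tau\ge\frac{1+\mu}4,\qquad V^2\le\frac{2+\mu}{2(1+4\mu)},\label{V}\\
(1+\mu)\,r\dot u^2\le(1-r)(2+2r+\mu).\label{udot}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{line}, $v$ increases from $0$ to $V$ and $w$ decreases to $V$. This gives the monotonicity of $r,\ell,u$ and the bounds on them. Since $r<\ell$, the sum $v+w$ decreases to $2V$, and $\ddot r=\dot w+\mu(\dot v+\dot w)<0$. The first bound in \eqref{V} follows from $\dot v\ge(1+\mu)/4$.

For the second bound, integrate $-\dot\ell\dot v$ over $[0,\tau]$ in two ways. Using $w\ge2V-v$ and $u\ge Z_0$, with $1<Z_0<2$, we get
\[
\frac{1+4\mu}2V^2\le\int\big((1+\mu)v+\mu w\big)\,dv=\int_1^{Z_0}(\ell^{-2}+\mu u^{-2})\,d\ell\le1-\frac1{Z_0}+\mu\frac{Z_0-1}{Z_0^2}\le\frac12+\frac\mu4 .
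\]
Hence $MV^2\le1+\mu/2<2F$, which gives the bounds on $E$.

Finally $0<(1+\mu)\dot u<\dot r$, so
\[
-(1+\mu)\dot u\ddot u\le\dot r\,\big(r^{-2}+1+2\mu(1+r)^{-2}\big).
\]
Integration from $t$ to $\tau$ yields $\frac{1+\mu}2\dot u^2\le\frac{1-r^2}r+\mu\frac{1-r}{1+r}$. Multiply by $2r$ and use $2r\le1+r$ to obtain \eqref{udot}.
\end{proof}

\begin{lemma}\label{unique}
For $\mu\ge0$, the Schubart orbit is unique up to scaling.
\end{lemma}

\begin{proof}
Scale two such orbits to the same $\tau$, and let $\delta$ denote differences. The function $\delta w\,\delta r-\delta v\,\delta\ell$ vanishes at $\tau$. It tends to $0$ at $0$, because $r=O(t^{2/3})$ and $w=O(t^{-1/3})$. Its derivative is
\[
2K(\delta v,\delta w)-\delta(r^{-2})\,\delta r-\delta(\ell^{-2})\,\delta\ell-\mu\,\delta(u^{-2})\,\delta u,
\]
a sum of nonnegative terms. All of them therefore vanish.
\end{proof}

\section{Binary collision at $t=0$ and the return map}\label{S3}

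We use the classical regularization of \cite[\S\S7--8]{SM}, which works in $\mathbb R^2$ and in $\mathbb R^3$. The change of variables
\[
\xi=|\bp|^2\br-2(\bp\cdot\br)\bp,\qquad \eta=\bp/|\bp|^2
\]
is canonical and commutes with orthogonal maps. It satisfies $\br=|\eta|^2\xi-2(\xi\cdot\eta)\eta$, $r|\bp|^2=|\xi|$ and $\br\wedge\bp=\xi\wedge\eta$. The function $r(H-E)$ is analytic near the collision set $\{\eta=0,\ |\xi|=2/(1+\mu)\}$. On its zero level it generates the flow on $\{H=E\}$, with $dt/r$ as the element of time. This flow is transverse at the collision to
\[
\Sigma=\{\xi\cdot\eta=0\},
\]
and all nearby collisions lie in $\Sigma$.

In the plane, fix $E$ and $J$ and factor out rotations. Coordinates on $\Sigma$ are then $Z$, its radial momentum $P$, and
\[
\phi=\arg(-\xi)-\arg\bZ,\qquad C=\br\wedge\bp .
\]
The symplectic form is $\Omega=dP\wedge dZ+dC\wedge d\phi$. A collision has $C=0$. The Schubart orbit meets $\Sigma$ at the point $\sigma_0$ with $(Z,P,\phi,C)=(Z_0,0,0,0)$, for $J=0$.

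Let $\Sigma_*=\{r=\ell\}$ be the section which the Schubart orbit crosses at $t=\tau$, and let $Q_J:\Sigma\to\Sigma_*$ be the flow map near the orbit. Let $\cS$ exchange bodies $2$ and $3$. Let $\cR$ reflect the plane and reverse time, and put $\cR_*=\cS\cR$. These involutions preserve $J$. The map $\cR$ preserves $\Sigma$, where it changes the signs of $P$ and $\phi$. The map $\cR_*$ preserves $\Sigma_*$ and fixes $Q_0(\sigma_0)$.

Follow the flow from $\Sigma$ to $\cS\Sigma$, that is, to the next close approach of bodies $1$ and $3$, and then apply $\cS$. Since $\cR_*$ reverses the flow and maps $\Sigma$ to $\cS\Sigma$, the resulting map is
\begin{equation}\label{half}
\cH_J=\cR\,Q_J^{-1}\,\cR_*\,Q_J .
\end{equation}
It is symplectic and analytic, also in $J$ and $\mu$. The Poincar\'e map is $\cH_J^2$.

At $J=0$, reflection in the line splits $DQ_0(\sigma_0)$ into a longitudinal block and a transverse block. In canonical coordinates on $\Sigma_*$, chosen below, we write them as
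\begin{equation}\label{blocks}
\begin{pmatrix}\delta Z_*\\ \delta P_*\end{pmatrix}=\begin{pmatrix}a_1&b_1\\c_1&d_1\end{pmatrix}\begin{pmatrix}\delta Z_0\\ \delta P_0\end{pmatrix},\qquad
\begin{pmatrix}\varphi_*\\ C_*\end{pmatrix}=\begin{pmatrix}a_2&b_2\\c_2&d_2\end{pmatrix}\begin{pmatrix}\phi_0\\ C_0\end{pmatrix}.
\end{equation}
Here $(\delta Z_0,\delta P_0,\phi_0,C_0)$ is a tangent vector at $\sigma_0$, and $a_kd_k-b_kc_k=1$.

\section{Variations along the line}\label{S4}

On the collinear part of $\Sigma_*$ we use the canonical coordinates $Z_*=u/2$ and $P_*=w-v$. The involution $\cR_*$ changes the sign of $P_*$.

\begin{proposition}\label{long}
For $\mu>0$ we have $a_1,b_1,d_1>0$ and $c_1<0$. As $\mu\to0$, $d_1$ has exact order $\mu$. For $\mu=0$ we still have $a_1>0>c_1$.
\end{proposition}

\begin{proof}
Consider the collinear solutions of energy $E$ which leave a collision of bodies $1$ and $2$ at $t=0$. Let $\delta$ denote the variation at fixed $t$ for the data $(\delta Z_0,\delta P_0)=(1,0)$ or $(0,1)$. When $\mu=0$ we consider only $(1,0)$.

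By the regularization, $r,Z,P$ are analytic in $t^{1/3}$ and in the data. The energy relation gives $r=(9(1+\mu)/2)^{1/3}t^{2/3}+O(t^{4/3})$. Hence $\delta r=O(t^{4/3})$ and $\delta\dot r=O(t^{1/3})$. The linearized equations are
\begin{equation}\label{lin}
\begin{aligned}
\delta\ddot r&=2\big((1+\mu)r^{-3}+\mu u^{-3}\big)\,\delta r-2\mu(\ell^{-3}-u^{-3})\,\delta\ell,\\
\delta\ddot\ell&=2\big((1+\mu)\ell^{-3}+\mu u^{-3}\big)\,\delta\ell-2\mu(r^{-3}-u^{-3})\,\delta r .
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 1: the signs of $\delta r$ and $\delta\ell$.}
Put $W=\ddot r\,\delta r-\dot r\,\delta\dot r$. Since $(\dot r,\dot\ell)$ also solves \eqref{lin},
\begin{equation}\label{W}
\dot W=2\mu(\ell^{-3}-u^{-3})(\dot r\,\delta\ell-\dot\ell\,\delta r),\qquad W(0)=(1+\mu)^2Z_0^{-2}\,\delta Z_0 .
\end{equation}
The initial value comes from varying $\frac{\dot r^2}{2(1+\mu)}-\frac1r=E-\frac{1+\nu}2P^2+\frac1\ell+\frac\mu u$ and letting $t\to0$.

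We have $\delta\ell=\delta Z_0+(1+\nu)\delta P_0\,t+O(t^{4/3})$. So for both sets of data, $\delta\ell$ and $W$ are positive for small $t>0$. As $\delta r/\dot r$ tends to $0$ and has derivative $-W/\dot r^2$, also $\delta r<0$ for small $t>0$. By \eqref{lin}, the functions $\delta\ell$ and $-\delta r$ are convex while both are positive. Their initial slopes are nonnegative. They are therefore positive, increasing and convex on $(0,\tau]$.

\medskip\noindent\textbf{Step 2: passage to $\Sigma_*$.}
By \eqref{end}, the arrival time varies by
\[
\delta\tau=\frac{\delta\ell(\tau)-\delta r(\tau)}{2MV}>0 .
\]
Let $\delta_*=\delta+\delta\tau\,\frac d{dt}$ at $t=\tau$; this is the variation on $\Sigma_*$. From $\dot u(\tau)=0$ and $\delta_*H=0$ we obtain
\begin{equation}\label{star}
\delta_*r=\delta_*\ell=\delta Z_*=\tfrac12\delta u(\tau),\qquad \delta_*(w-v)=\delta P_*,\qquad \delta_*(v+w)=-\frac{2F}{MV}\,\delta Z_* .
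\end{equation}

\medskip\noindent\textbf{Step 3: the column $(a_1,c_1)$.}
Take the data $(1,0)$, and write $X=(r,\ell)$, $Y=(w,-v)$. By homogeneity, the function $2X\cdot\delta Y+Y\cdot\delta X$ has derivative $3\,\delta H=0$. It tends to $0$ as $t\to0$. If $\delta$ is replaced by $d/dt$, the same expression equals $2E$. If $\delta$ is replaced by $\delta_*$, it equals $2c_1$. Consequently
\[
c_1=E\,\delta\tau<0 .
\]
Next, $\delta X\cdot\delta Y$ tends to $0$ as $t\to0$. It is strictly increasing, because $K$ is convex and $U$ is strictly convex in $X$. By \eqref{end} and \eqref{star}, its value at $\tau$ is
\[
a_1(c_1+4F\delta\tau)=a_1(E+4F)\,\delta\tau .
\]
Since $E>-2F$, we conclude that $a_1>0$.

\medskip\noindent\textbf{Step 4: the column $(b_1,d_1)$.}
Take the data $(0,1)$, and let $\lambda=\delta\ell(\tau)$ and $\rho=-\delta r(\tau)$. Then $b_1=(\lambda-\rho)/2$. The value $W(\tau)$ is unchanged if $\delta$ is replaced by $\delta_*$. Since $\dot r=\frac M2(v+w)+\frac12(w-v)$, \eqref{star} gives
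\begin{equation}\label{d1}
\tfrac12MV\,d_1=\mu F(\lambda-\rho)-W(\tau).
\end{equation}
Convexity of $\delta\ell$ and concavity of $r$ give $\delta\ell\le\lambda t/\tau\le\lambda r$. Also $\dot\ell\,\delta r>0$, and $\ell^{-3}-u^{-3}\le1-(1+r)^{-3}$ because $\ell\ge1$. So by \eqref{W},
\[
W(\tau)\le2\mu\lambda\int_0^1r\big(1-(1+r)^{-3}\big)\,dr=\tfrac34\mu\lambda .
\]
On the other hand, convexity of $-\delta r$ and \eqref{V} give
\[
W(\tau)\ge\Big(F+\frac{MV}\tau\Big)\rho\ge\frac{5+4\mu+2\mu^2}4\,\rho .
\]
Hence $\rho\le3\mu\lambda/(5+4\mu+2\mu^2)<\lambda$, and $b_1>0$. Substituting in \eqref{d1},
\[
\tfrac12MV\,d_1\ge\mu\lambda\,\frac{5-3\mu+3\mu^2+2\mu^3}{4(5+4\mu+2\mu^2)}>0 .
\]

It remains to consider $\mu\to0$. The Schubart orbit is a zero of $Z_0\mapsto P_*$, and $c_1\ne0$ for all $\mu\ge0$. By the implicit function theorem and Lemma \ref{unique}, the orbit depends analytically on $\mu\in[0,\infty)$, and so do the matrices \eqref{blocks}. Since $\lambda\ge\tau$, the last inequality bounds $d_1/\mu$ from below near $\mu=0$. By \eqref{d1} and $W(\tau)>0$, it is also bounded from above.
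\end{proof}

\section{Variations across the line}\label{S5}

Let $\varphi=\arg\br-\arg\bZ$, which is conjugate to $C$. Write \eqref{ham} in polar coordinates and linearize at the Schubart orbit in $(\varphi,C,J)$. The result is
\begin{equation}\label{trans}
\dot\varphi=AC-fJ,\qquad \dot C=-B\varphi,
\end{equation}
where
\[
f=\frac{1+\nu}{Z^2},\qquad A=\frac{1+\mu}{r^2}+f,\qquad B=\nu rZ(\ell^{-3}-u^{-3}).
\]
For $J=0$ this is equivalent to the linearization of Montgomery's equation for the signed area of the triangle \cite{Mont}. We identify its boundary data at both ends.

At $t=0$, put $\hat\varphi=\varphi+\dot rC$. Since $A+\ddot r=f+\mu(\ell^{-2}-u^{-2})$, $B=O(r^2)$ and $\dot r^2=O(1/r)$, the system for $(\hat\varphi,C)$ has continuous coefficients on $[0,\tau]$. In complex notation $-\xi=\bp^2\,\overline{\br}$. So, to first order,
\[
\arg(-\xi)-\arg\bZ=\varphi+\frac{2(1+\mu)}{r\dot r}\,C=\hat\varphi+o(1)\,C\qquad(t\to0).
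\]
The data in \eqref{blocks} are therefore $\phi_0=\hat\varphi(0)$ and $C_0=C(0)$.

At $t=\tau$, the involution $\cR_*$ preserves $\Delta=\bZ\wedge\br$ and reverses $\dot\Delta$. To first order $\Delta=rZ\varphi$, and \eqref{end} gives
\begin{equation}\label{area}
\dot\Delta=Z\big(A(C+\kappa\varphi)-fJ\big)\quad\text{at }t=\tau,\qquad \kappa=\frac{2\mu V}{A(\tau)}=\nu(1+\nu)V .
\end{equation}
We take $\varphi_*=\varphi(\tau)$ and $C_*=C(\tau)+\kappa\varphi(\tau)$. These coordinates are canonical, and for $J=0$ the derivative of $\cR_*$ changes the sign of $C_*$.

\begin{lemma}\label{first}
Let $\mu>0$ and $J=0$. Suppose that a solution of \eqref{trans} has $(\hat\varphi,C)=(1,0)$ at some time $t_0\in[0,\tau)$. Then $\varphi_*>0$ and $C_*>0$. In particular $a_2,c_2>0$.
\end{lemma}

\begin{proof}
While $\varphi>0$, the function $z=-C/\varphi$ is nonnegative and satisfies $\dot z=B+Az^2$. We compare it with
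\[
\bar z=\nu(1+\nu)\,vr .
\]
As $r\le\ell$, we have $(1+\nu)r\le Z\le(1+\nu)\ell$. The upper bound gives $\nu(1+\nu)r\dot v>\nu rZ\ell^{-3}>B$. The lower bound gives
\[
\nu(1+\nu)Ar^2\le\nu(1+\nu)(1+\mu)+\nu=2\mu .
\]
Since $\dot r\ge Mv>2\mu v$, it follows that $\nu(1+\nu)v\dot r>A\bar z^2$. Adding the two estimates, $\dot{\bar z}>B+A\bar z^2$ on $(0,\tau]$.

We have $z<\bar z$ just after $t_0$. This is clear for $t_0>0$. For $t_0=0$, it holds because $z=O(t^{7/3})$ while $\bar z$ has exact order $t^{5/3}$. Hence $z<\bar z$ persists. Since $\dot\varphi=-Az\varphi$, the function $\varphi$ cannot vanish. Finally $\bar z(\tau)=\kappa$, so $C_*=\varphi_*(\kappa-z(\tau))>0$.
\end{proof}

The second column needs the following inequality.

\begin{lemma}\label{barrier}
For $\mu>0$, the function $\bar y=(1+\mu)\dot u$ satisfies $\dot{\bar y}<-A-B\bar y^2$ on $(0,\tau]$.
\end{lemma}

\begin{proof}
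Let $x=r/\ell$, so that $0<x\le r\le1$ and $Z=(1+\nu x)\ell$. Use \eqref{rel} and multiply by $\ell^2/(1+\mu)$. The claim becomes
\begin{equation}\label{key}
\mu(1+\nu x)\big(1-(1+x)^{-3}\big)\,r\dot u^2<1-\frac{1-\nu^2}{(1+\nu x)^2}+\frac{2\mu}{(1+x)^2}.
\end{equation}
Put $S=(1-x)\big((1+x)^3-1\big)=3x-2x^3-x^4$. The right side of \eqref{udot} decreases in $r$, so we may replace $r$ by $x$ there. The left side of \eqref{key} is then at most
\[
\frac{2\nu}{(1+x)^2}\Big[(1+\nu x)S+\frac\mu2S\Big].
\]
On the right side of \eqref{key},
\[
1-\frac{1-\nu^2}{(1+\nu x)^2}=\frac{2\nu x+\nu^2(1+x^2)}{(1+\nu x)^2}\ge\frac{2\nu x}{1+\nu x}\ge\frac{2\nu x}{1+x},
\]
and $\mu=\nu(1+\mu)$. So that side is at least $\frac{2\nu}{(1+x)^2}[1+x+x^2+\mu]$.

Now $S\le3x-2x^3\le\sqrt2<3/2$, whence $\mu(1-S/2)\ge\nu/4$. It therefore suffices to show that
\[
(1+\nu x)S<1+x+x^2+\frac\nu4 .
\]
Both sides are affine in $\nu\in[0,1]$. At $\nu=0$ the right side exceeds the left by $(1-x)^2+2x^3+x^4>0$. At $\nu=1$,
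\[
(1+x)S-x-x^2=(2x-2x^3)+(2x^2-3x^4)-x^5\le\frac4{3\sqrt3}+\frac13<\frac54 .\qedhere
\]
\end{proof}

\begin{proposition}\label{second}
For $\mu>0$ we have $b_2<0$. For $0<\mu\le3/2$ we have $d_2>0$. For $\mu=0$ we have $b_2=c_2=0$.
\end{proposition}

\begin{proof}
Take $J=0$ and $(\phi_0,C_0)=(0,1)$, and let $y=-\varphi/C$. Then
\[
\dot y=-A-By^2,\qquad \dot C=ByC,\qquad y-\dot r=-\hat\varphi/C\to0\quad(t\to0).
\]
Since $\bar y=\dot r-Mv$, also $y-\bar y\to0$. Let $\mu>0$. By Lemma \ref{barrier},
\[
\frac d{dt}(y-\bar y)>-B(y+\bar y)(y-\bar y),
\]
and $B(y+\bar y)$ is bounded near $t=0$. Hence $y>\bar y\ge0$ as long as $C>0$, and $C$ increases during that time. So $C>0$ and $y>0$ on all of $(0,\tau]$.

Next, $y-\dot r$ has derivative $-f-\mu(\ell^{-2}-u^{-2})-By^2<0$. Thus $0<y(\tau)<MV$, and
\[
b_2=-C(\tau)y(\tau)<0,\qquad d_2=C(\tau)\big(1-\kappa y(\tau)\big)>C(\tau)(1-\kappa MV).
\]
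For $\mu\le3/2$, \eqref{V} gives
\begin{equation}\label{last}
\kappa MV=\frac{\mu M^2V^2}{(1+\mu)^2}\le\Big(1-\frac1{(1+\mu)^2}\Big)\Big(\frac12+\frac{2\mu^2}{1+4\mu}\Big)\le\frac{21}{25}\cdot\frac87<1 .
\end{equation}
So $d_2>0$.

If $\mu=0$, then $B=\kappa=0$, so $c_2=0$. In that case $y=\dot u$, so $b_2=0$.
\end{proof}

\section{Linear stability and H\'enon's family}\label{S6}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{half} and the action of the two involutions, $L=D\cH_0(\sigma_0)$ is the direct sum of
\[
L_1=\begin{pmatrix}2a_1d_1-1&2b_1d_1\\2a_1c_1&2a_1d_1-1\end{pmatrix},\qquad
L_2=-\begin{pmatrix}1+2b_2c_2&2b_2d_2\\2a_2c_2&1+2b_2c_2\end{pmatrix}.
\]
As $L$ is symplectic, it preserves the quadratic form
\begin{equation}\label{form}
\Omega(X,LX)=-2a_1c_1\,\delta Z_0^2+2b_1d_1\,\delta P_0^2+2a_2c_2\,\phi_0^2-2b_2d_2\,C_0^2 .
\end{equation}
The first two coefficients are positive for all $\mu>0$, by Proposition \ref{long}. The last two are positive for $0<\mu\le3/2$, by Lemma \ref{first} and Proposition \ref{second}. A linear map preserving a definite form is conjugate to an orthogonal map. This applies to $L_1^2$ for all $\mu>0$, and to $L^2$ for $0<\mu\le3/2$.
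\end{proof}

In these ranges of $\mu$, the eigenvalues of $L_k$ are $e^{\pm i\theta_k}$ with $0<\theta_k<\pi$, where
\begin{equation}\label{theta}
\cos^2\frac{\theta_1}2=a_1d_1,\qquad \cos^2\frac{\theta_2}2=-b_2c_2 .
\end{equation}
Definiteness of \eqref{form} says that the two pairs have the same Krein signature (see \cite{YS}). Stability therefore survives perturbation even if $\theta_1=\theta_2$.

\begin{proof}[Proof of Theorem \ref{T2}]
Since $1$ is not an eigenvalue of $L$, the map $\cH_J$ has a unique fixed point $\sigma_J$ near $\sigma_0$, analytic in $J$. Let $\gamma_J$ be its orbit. The invariant form $\Omega(X,D\cH_J(\sigma_J)X)$ remains definite for small $J$. So $\gamma_J$ is linearly stable in the plane.

\medskip\noindent\textbf{Absence of collisions.}
By \eqref{half}, $\cR\cH_J\cR=\cH_J^{-1}$. Uniqueness gives $\cR\sigma_J=\sigma_J$, and then \eqref{half} shows that $\cR_*$ fixes $Q_J(\sigma_J)$. Hence $\phi=0$ at $\sigma_J$, and $\dot\Delta=0$ where $\gamma_J$ meets $\Sigma_*$.

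Differentiate at $J=0$. We obtain a solution of \eqref{trans} with $J=1$ and $\phi_0=0$. Its initial value $C_0$ is the derivative of $C(\sigma_J)$. By \eqref{area} it has $C_*=f(\tau)/A(\tau)>0$. Variation of constants in the variables $(\hat\varphi,C)$ gives
\[
C_*=d_2C_0-\int_0^\tau f(t_0)\,k(t_0)\,dt_0 ,
\]
where $k(t_0)>0$ is the value of $C_*$ in Lemma \ref{first}. As $d_2>0$, we get $C_0>0$.

So for small $J\ne0$, the angular momentum of the pair $(1,2)$ at its close approach is nonzero and has the sign of $J$. The same holds for the pair $(1,3)$, by the symmetry $\cS$. An orbit near the Schubart orbit can have a collision only on $\Sigma$ or $\cS\Sigma$. This proves (a).

\medskip\noindent\textbf{Stability in space.}
Construct $\Sigma$ and the map $\cH$ in $\mathbb R^3$, fixing only the energy. Then $\cH$ is symplectic and commutes with $O(3)$. It sends a lift of $\sigma_J$ to its image under a rotation about the vertical axis. The angle $\psi_J$ of this rotation is continuous in $J$, and $\psi_0=\pi$.

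Compose $\cH$ with the inverse rotation and differentiate at that point. The derivative is the direct sum of a planar block and a symplectic $4\times4$ vertical block $N_J$, continuous in $J$. At $J=0$, the $4\times4$ block of planar variations across the line has eigenvalues $1,1,e^{\pm i\theta_2}$. The two eigenvalues $1$ correspond to rotation and to $J$. A quarter turn about the line carries these variations to the vertical ones. The rotation by $\psi_0=\pi$ acts as $-1$ on the former and as $+1$ on the latter. So $N_0$ has eigenvalues $-1,-1,-e^{\pm i\theta_2}$.

The last two are simple and nonreal. By symplecticity they continue to simple eigenvalues of $N_J$ on the unit circle. For $J\ne0$, the variations which tilt the plane of motion span an invariant symplectic plane of $N_J$. Its eigenvalues $e^{\pm i\psi_J}$ are close to $-1$. Its symplectic complement consists of the vertical variations which preserve the angular momentum vector, and carries the two simple eigenvalues just found. Together with planar stability, this proves (b).
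\end{proof}

\section{Nonlinear stability}\label{S7}

\begin{lemma}\label{indep}
The functions $\theta_1$ on $(0,\infty)$ and $\theta_2$ on $(0,3/2]$ are analytic in $\mu$. The functions $1,\theta_1,\theta_2$ are linearly independent on every subinterval of $(0,3/2]$.
\end{lemma}

\begin{proof}
The matrices \eqref{blocks} are analytic on $[0,\infty)$, as shown at the end of Section \ref{S4}. By \eqref{theta} and Proposition \ref{long}, $\pi-\theta_1$ has exact order $\sqrt\mu$ as $\mu\to0$. By Proposition \ref{second}, $b_2c_2=O(\mu^2)$, so $0<\pi-\theta_2=O(\mu)$. These asymptotics rule out a linear relation near $\mu=0$, and analyticity rules it out on every interval.
\end{proof}

It follows that the four multipliers $e^{\pm2i\theta_1},e^{\pm2i\theta_2}$ are distinct for all $\mu\in(0,3/2]$ outside a finite set $\mathcal E$. We use two theorems of R\"ussmann.
\begin{enumerate}
\item[(R1)] An elliptic fixed point of a real analytic area-preserving map is Lyapunov stable if its rotation number is Diophantine \cite{R02}.
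\item[(R2)] Let $H_0(I)$ be real analytic near the closure of a bounded domain, and suppose that the image of $\nabla H_0$ lies in no hyperplane through the origin. Consider real analytic perturbations of $H_0$ which tend to zero on a fixed complex neighborhood. Then invariant tori close to the tori $I=\text{const}$ fill the phase space, up to a set whose measure tends to zero \cite{R01,Sev}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T3}]
(a) The function $\theta_1$ is analytic and nonconstant, so $\theta_1/\pi$ is Diophantine for almost every $\mu>0$. Apply (R1) to the collinear Poincar\'e map. This gives orbital stability within the energy level. Nearby energy levels are obtained from it by scaling, so the orbit is stable in the whole collinear phase space.

(b) We use the known device of treating a parameter as an additional action. Cover $(0,3/2)\setminus\mathcal E$ by countably many small compact intervals $\mathcal I$ disjoint from $\mathcal E$, and fix one of them. For small $J\ne0$, the orbit $\gamma_J$ is analytic in $\mu\in\mathcal I$ and has simple multipliers $e^{\pm2\pi i\omega_k(\mu)}$, $k=1,2$. At $J=0$ we have $\omega_k\equiv\pm\theta_k/\pi$ modulo $1$. By Lemma \ref{indep} and continuity, $1,\omega_1,\omega_2$ are linearly independent on $\mathcal I$ for all small $J$. Fix such a $J$.

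By isoenergetic reduction and Floquet's theorem, the flow near $\gamma_J$ in its reduced energy level is orbitally equivalent to that of a Hamiltonian
\[
\omega_1(\mu)I_1+\omega_2(\mu)I_2+O(|I|^{3/2}),\qquad I_k=\tfrac12(X_k^2+Y_k^2).
\]
This Hamiltonian is $2\pi$-periodic in time, and analytic in $(X,Y)$, time and $\mu$. Rescale $I=\varepsilon^2\tilde I$, with $\tilde I\in[1,2]^2$. Introduce an action $e$ conjugate to time, and a cyclic angle conjugate to $\mu$. We obtain an autonomous Hamiltonian
\[
e+\omega(\mu)\cdot\tilde I+O(\varepsilon),
\]
which conserves $\mu$ and has the same equations for the original variables. Its unperturbed frequency map is
\[
(e,\tilde I,\mu)\mapsto\big(1,\ \omega_1(\mu),\ \omega_2(\mu),\ \omega'(\mu)\cdot\tilde I\big).
\]
A linear relation among these components cannot involve the last one, which alone depends on $\tilde I$. The first three are independent. So (R2) applies.

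Given $n\in\mathbb N$, let $\mathcal B_n$ be the set of $\mu\in\mathcal I$ for which the orbits staying in $\{|I|\le1/n\}$ forever have measure zero. For small $\varepsilon$, all the invariant tori lie in this region. By Fubini's theorem, the measure of their complement is at least a fixed multiple of $|\mathcal B_n|$. Letting $\varepsilon\to0$ gives $|\mathcal B_n|=0$.

Thus for each small $J\ne0$, the assertion holds for almost every $\mu\in\mathcal I$. A second application of Fubini's theorem, in $(\mu,J)$, proves (b).
\end{proof}

\begin{remark}\label{unequal}
The equality $m_2=m_3$ can be relaxed. Let $\mu\in(0,3/2]\setminus\mathcal E$. The four planar multipliers are then simple and lie on the unit circle. So the Schubart orbit and the family $\gamma_J$ persist, linearly stable in the plane, for all masses near $(1,\mu,\mu)$. At each of the two close approaches, the angular momentum of the pair vanishes for $J=0$ and has positive derivative in $J$. The orbits with small $J\neq0$ therefore remain collision-free. Linearly stable interplay orbits thus exist for an open set of masses whose closure contains the equal masses.
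\end{remark}

\end{document}
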